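# The dimension of Liouville quantum gravity is continuously differentiable, and its derivative gives the thickness of geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hausdorff dimension $d_\gamma$ of the $\gamma$-Liouville quantum gravity metric is a $C^1$ function of $\gamma\in(0,2)$. We also prove that, for each $\gamma$, almost every point of every geodesic is a thick point of the Gaussian free field with one deterministic thickness. This thickness is $\frac{d}{d\xi}(\xi Q)$, and the length measure of every geodesic has exact Euclidean dimension $(2-\gamma^2/2)/(d_\gamma-\gamma d_\gamma')$. The proof rests on a zero–one law for the field seen from a typical point of a geodesic.

## 1. Introduction

Let $h$ be a whole-plane Gaussian free field (GFF) with circle averages $h_r(z)$, normalized by $h_1(0)=0$. For $\gamma\in(0,2)$, the Liouville quantum gravity (LQG) metric $D_h$ was constructed in [DDDF, GM21]. Its Hausdorff dimension is a constant $d_\gamma$ [DG20, GP22], whose value is known only for $\gamma=\sqrt{8/3}$, where it equals $4$. Put
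$$\xi=\frac{\gamma}{d_\gamma},\qquad Q=\frac2\gamma+\frac\gamma2 .$$
By [DG20], $\gamma\mapsto\xi$ is an increasing homeomorphism from $(0,2)$ onto an interval $(0,\xi_c)$. We regard $Q$ as a function of $\xi$ and set
$$a(\xi)=\xi Q(\xi).$$
The distance exponent of Liouville first passage percolation is $1-a(\xi)$.

### Previous results

*Dependence on $\gamma$.* Ding and Gwynne [DG20] proved that $d_\gamma$ is continuous and strictly increasing. Gwynne and Pfeffer [GP19] proved Lipschitz bounds for $a$, and differential inequalities valid at almost every $\xi$. Their comparison inequalities were recently sharpened by Cardoso-Perelló and Contreras-Hip [CC]. Kavvadias [K25] proved that the metric itself is continuous in $\gamma$. These results give differentiability almost everywhere, but do not exclude corners. To our knowledge, differentiability was not known at any specified $\gamma$.

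*The field along a geodesic.* The question of the typical thickness of the field along a geodesic is raised in [DDG, Problem 5.3]. Zero–one laws for extremal statistics, such as the largest and smallest thickness on a geodesic, are due to Gwynne, Pfeffer and Sheffield [GPS] and Bhatia and Kavvadias [BK26]. The latter authors point out that their method gives no information on the average thickness. Related work treats averages over large scales along a geodesic ray [BBG], and the local limit of the Brownian sphere at a point of a geodesic [Mo].

### New results

**Theorem 1.** *The function $\gamma\mapsto d_\gamma$ is $C^1$ on $(0,2)$. The function $Q$ is $C^1$ on $(0,\xi_c)$, and $Q'<0$.*

**Theorem 2.** *Fix $\gamma\in(0,2)$ and put*
$$\alpha=a'(\xi),\qquad \Delta=\xi(Q-\alpha)=-\xi^2Q'(\xi)=\frac{2-\gamma^2/2}{d_\gamma-\gamma d_\gamma'}>0 .$$
*Almost surely, for every unit-speed geodesic $\Gamma:[0,T]\to\mathbb C$ and Lebesgue-almost every $t$, the point $z=\Gamma(t)$ satisfies*
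$$\lim_{r\downarrow0}\frac{h_r(z)}{\log(1/r)}=\alpha,\qquad 
\lim_{r\downarrow0}\frac{\log \operatorname{Leb}\{s:|\Gamma(s)-z|<r\}}{\log r}=\Delta,\qquad
\lim_{s\to0}\frac{\log|\Gamma(t+s)-z|}{\log|s|}=\frac1\Delta .$$

A *germ function* is a bounded, jointly measurable function $\theta(g,z)$ of a distribution $g$ and a point $z$ with the following property: $\theta(g,z)=\theta(g',z')$ whenever, for some $k\in\mathbb Z$, the distribution $g(z+2^k\cdot)-g'(z'+\cdot)$ is constant near $0$.

**Theorem 3.** *Fix $\gamma\in(0,2)$. For each germ function $\theta$ there is a constant $m$ such that almost surely, for every geodesic $\Gamma$, we have $\theta(h,\Gamma(t))=m$ for almost every $t$.*

We do not compute $d_\gamma$ explicitly. Theorem 2 shows that each of the functions $d_\gamma$, $\alpha(\gamma)$, $\Delta(\gamma)$ determines the other two. For example,
$$\frac{d_\gamma}{\gamma}=\sqrt6+\int_\gamma^{\sqrt{8/3}}\frac{2-s^2/2}{s^2\,\Delta(s)}\,ds .$$
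Thus the candidate formula $d_\gamma=2+\gamma^2/2+\gamma/\sqrt6$ of [DG20] holds for all $\gamma$ if and only if $\Delta\equiv1$. Note that $\Delta$ is the dimension of the length measure, and is only a lower bound for the dimension of the curve.

### Method

We start from an idea that Jackson [J] used for Liouville Brownian motion. He runs two clocks with different parameters along one path, samples a time from one clock, and reads off the growth of the other from the thickness of the field at the sampled point. Our clocks are the lengths with parameters $\xi$ and $\xi+\delta$. At resolution $\varepsilon$ they differ by the factor $\varepsilon^{a(\xi+\delta)-a(\xi)}e^{\delta h_\varepsilon}$, which suggests $\alpha=a'(\xi)$. Analogous links between derivatives and geodesic statistics are classical in first passage percolation; see [Ba].

In [J] the path is independent of the field, and Girsanov's theorem identifies the thickness. A geodesic is a function of the field, and it changes with $\delta$. We replace Girsanov's theorem by Theorem 3, proved in Section 3. Section 4 deduces a law of large numbers along a subsequence of scales. Section 5 turns this into exponential estimates that allow the path to change. Section 6 concludes.

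The use of bump functions and counting in Section 3 follows ideas in [GM21, DG23, BK25]. The greedy covering in Section 5 is modelled on the proof of the ergodic theorem in [KW].

## 2. Notation and inputs

Write $r_k=2^{-k}$, $A(z;r,R)=\{r<|\cdot-z|<R\}$ and $A(r,R)=A(0;r,R)$. We write $D=D_h=D_h^\xi$, and $D(\cdot,\cdot;U)$ for the internal metric in $U$. Paths of finite length are parametrized by $D$-length, and $\int_Pf=\int f(P(t))\,dt$. All $\sigma$-fields are completed.

For an annulus $A$, a *crossing* is a path joining its boundary circles, and $\operatorname{across}A$ is the least length of a crossing. A *loop* is a closed path in $A$ with nonzero winding number about the centre, and $\operatorname{around}A$ is the infimum of the lengths of loops. Every crossing meets every loop. Consequently:

$(\ast)$ If both endpoints of a geodesic lie outside the outer circle of $A$, then the set of times it spends in the inner disc has diameter at most $\operatorname{around}A$.

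We use the following known results.

**(P1)** [GM21, DFGPS, MQ] Almost surely $D_h$ is a proper length metric inducing the Euclidean topology. For open $U$, the metric $D_h(\cdot,\cdot;U)$ is determined by $h|_U$. For continuous $f$, the $D_{h+f}$-length of $P$ is $\int_Pe^{\xi f}$. For fixed $q,r$, the field $h^{q,r}=h(q+r\cdot)-h_r(q)$ has the law of $h$, and almost surely
$$D_h(q+r\cdot,q+r\cdot)=\omega(q,r)\,D_{h^{q,r}},\qquad \omega(q,r):=r^{a(\xi)}e^{\xi h_r(q)} .$$
For fixed $x,y$, the geodesic $\Gamma_{x,y}=\Gamma_{x,y}(h)$ is almost surely unique.

**(P2)** [DFGPS, Theorems 1.7 and 1.9] There is $\beta=\beta(\xi)>0$ such that almost surely $D(x,y)\le C|x-y|^\beta$ on each compact set, with $C$ random. For a fixed annulus, $1/\operatorname{across}A$ and $\operatorname{around}A$ have finite moments of all positive orders. (A loop is obtained by joining finitely many crossings of rectangles.)

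**(P3)** [BK25, Theorem 2, Propositions 5 and 6] Almost surely, the following hold for every geodesic $P:[0,T]\to\mathbb C$.

* (a) If geodesics $P_n$ converge to $P$ in the Hausdorff sense, then the symmetric difference of $P_n$ and $P$ is eventually contained in any given neighbourhood of the endpoints of $P$.
* (b) For $0<s<t<T$, the path $P|_{[s,t]}$ is the only geodesic between its endpoints.
* (c) For $0<s<t<T$, the path $P|_{[s,t]}$ is contained in a geodesic with rational endpoints.

**(P4)** [GM20, Lemma 3.1] Given $0<s_1<s_2<1$, $\eta\in(0,1)$ and $L>0$, there are $p<1$ and $c<\infty$ with the following property. Suppose $R_{k+1}\le s_1R_k$, and that $E_k$ is an event of probability at least $p$ determined by $(h-h_{R_k}(0))|_{A(s_1R_k,s_2R_k)}$. Then the probability that more than $\eta N$ of $E_1,\dots,E_N$ fail is at most $ce^{-LN}$.

**(P5)** [K25, Theorem 1.5] If $\xi_n\to\xi$ in $(0,\xi_c)$, there are constants $c_n>0$ such that $c_nD_h^{\xi_n}\to D_h^\xi$ locally uniformly, in probability.

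We use (P5) only to prove that the derivative is continuous.

**Lemma 2.1.** *Let $U,U'$ be discs with disjoint closures. The joint law of $h|_U$ and $h|_{U'}$, each taken modulo constants, is equivalent to the product of their laws.*

*Proof.* Take a disc $U''\supset\overline U$ whose closure misses $\overline{U'}$. Condition on $h$ outside $U''$, modulo constants. In $U''$ the field is then a zero-boundary GFF plus a harmonic function. On $U$, this harmonic function agrees with a smooth function compactly supported in $U''$. By the Cameron–Martin theorem, the conditional law of $h|_U$ modulo constants is almost surely equivalent to one fixed law, and hence to its marginal law. ∎

Let $\rho\le1/4$ be a power of $2$, and let $E$ be an event determined by $h|_{A(\rho,3)}$. Let $q_k(z)$ be the lower left corner of the half-open square of the grid $\frac14\rho r_k\mathbb Z^2$ that contains $z$. Thus $|q_k(z)-z|<\rho r_k/2$. We say that $E$ *occurs at* $(z,k)$ if $h^{q_k(z),r_k}\in E$.

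**Lemma 2.2.** *For $\eta\in(0,1)$ there is $p(\rho,\eta)<1$ with the following property. If $\mathbb P(E)\ge p(\rho,\eta)$, then almost surely, for each $R$ and all large $n$,*
$$\sup_{|z|\le R}\#\{0\le k<n: E\text{ fails at }(z,k)\}\le\eta n .$$

*Proof.* For fixed $z$, occurrence at $(z,k)$ is determined by $h$ modulo constants on $A(z;\rho r_k/2,4r_k)$. Choose $j$ with $2^{-j}\le\rho/16$. Apply (P4) to each residue class of $k$ modulo $j$, with radii $8r_k$, $s_1=\rho/16$, $s_2=1/2$, $L=2j$ and $\eta/2$ in place of $\eta$. The probability of more than $\eta n$ failures at $z$ is then $O(e^{-2n})$.

The count is the same at $z$ and at $q_n(z)$, so only $O(4^n)$ points need be considered. Since $4<e^2$, the Borel–Cantelli lemma applies. ∎

## 3. The zero–one law

Let $\ell_h$ be the one-dimensional Hausdorff measure of $D_h$, restricted to the union of the interiors of all geodesics. On each geodesic it is arclength. By (P3c), it is carried by countably many geodesics with rational endpoints. Hence
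$$\mathbf M(dh,dz)=\mathbb P(dh)\,\ell_h(dz)$$
is $\sigma$-finite.

Inside an open set $U$, it suffices to use geodesics between rational $x,y\in U$ with $D(x,y)<D(x,\partial U)$. Therefore $\ell_h|_U$ is determined by $h|_U$. Under translations, dilations and addition of constants, $\ell_h$ transforms as lengths do.

Theorem 3 says that $\theta$ is $\mathbf M$-almost everywhere constant. Suppose it is not. Then for some $c$ both sets
$$\Theta_1(h)=\{z:\theta(h,z)>c\},\qquad\Theta_2(h)=\{z:\theta(h,z)\le c\}$$
have positive $\ell_h$-measure with positive probability. We will show that a geodesic must then mix these two sets at many small scales, which is impossible for disjoint sets.

**Lemma 3.1.** *Almost surely, $\ell_h(\Theta_i\cap U)>0$ for $i=1,2$ and every nonempty open $U$.*

*Proof.* By (P1) and the germ property, the probability $p$ of $\{\ell_h(\Theta_i\cap B(x,2^k))>0\}$ does not depend on $x$ or on $k\in\mathbb Z$. As $k\to\infty$ these events increase to $\{\ell_h(\Theta_i)>0\}$. So they all agree almost surely with that event, and $p>0$. Lemma 2.1, applied to two separated discs, gives $p(1-p)=0$. Thus $p=1$. ∎

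Put $V=A(1/4,3)$. Fix a sequence $f_1,f_2,\dots$ of nonpositive functions in $C_c^\infty(V)$ with the following property: for each compact $K$, open $U$ with $K\subset U\subset V$, and integer $L\ge1$, some $f_n$ is supported in $U$ and equals $-L$ on $K$. Such a sequence is obtained from finite unions of rational discs.

Let $\mathcal F_N$ be the following event. For all rational $x,y\notin B(0,3)$ such that $\Gamma_{x,y}(h)$ meets $B(0,1/2)$, there is $n\le N$ for which $g=h+f_n$ satisfies
$$\ell_g\big(\Gamma_{x,y}(g)\cap B(0,1)\cap\Theta_i(g)\big)\ge1/N,\qquad i=1,2 .$$

**Lemma 3.2.** *There are events $\mathcal E_N$, determined by $h|_V$, such that $\mathcal E_N\subset\mathcal F_N$ up to null sets and $\mathbb P(\mathcal E_N)\to1$.*

*Proof.* Work on the full-measure set where the almost sure statements above hold. For each field in this set we find an $N$ such that $\mathcal F_N$ holds for every field in the set with the same restriction to $V$. The increasing events $\mathcal E_N=\{\mathbb P(\mathcal F_N\mid h|_V)=1\}$ then have the required properties.

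*Step 1: local choices.* Let $\mathbb D$ be the closed unit disc, and define $b>0$ by
$$20b=\min\big\{D\big(\overline{A(1/2,1)},\partial V\big),\ \operatorname{across}A(1/2,1)\big\}.$$
The conditions in this step involve only lengths of paths in $V$, the sets $\Theta_i\cap V$, and distances of at most a few times $b$ near $\overline{A(1/2,1)}$. They therefore depend only on $h|_V$.

By Lemma 3.1, there are disjoint geodesics $\Sigma_1,\Sigma_2\subset A(1/2,1)$ of length less than $b$, with interior points $p_1,p_2$, such that every neighbourhood of $p_i$ in $\Sigma_i$ meets $\Theta_i$ in positive length.

Cover $\partial\mathbb D$ by finitely many closed arcs of $D$-diameter at most $b$. We make the following choices for each ordered pair $(I,I')$ of disjoint arcs of the cover.

Choose a simple curve from $I$ to $I'$, with interior in $A(1/2,1)$, which traverses first $\Sigma_1$ and then $\Sigma_2$. It exists by the Schoenflies theorem, and need not have finite length. Let $\sigma_i\subset\Sigma_i$ be the segment of length $s$ centred at $p_i$. Remove the interiors of $\sigma_1,\sigma_2$ from the union of $I$, the curve and $I'$. This leaves three disjoint compact connected sets $T_0\supset I$, $T_1$ and $T_2\supset I'$.

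For small enough $s\in(0,b)$, each $\sigma_i$ lies in the interior of $\Sigma_i$, and the following hold.

* (a) $D(T_{i-1},T_i)=s$ for $i=1,2$, and this distance is attained only at the endpoints of $\sigma_i$.
* (b) $D(T_0,T_2)\ge3s$.
* (c) Each $z\in T_1\cup T_2$ satisfies $D(z,I')\le b$ or $D(z,\partial\mathbb D)\ge3s$. The same holds for $T_0\cup T_1$ with $I$ in place of $I'$.

For (a), compactness shows that as $s\to0$, any two points of $T_{i-1}$ and $T_i$ at distance at most $s$ must approach $p_i$. They then lie on the geodesic $\Sigma_i$, where the claim is clear. For (b), $D(T_0,T_2)$ stays bounded below as $s\to0$. For (c), $T_1\cup T_2$ lies in a compact set, independent of $s$, that meets $\partial\mathbb D$ only in $I'$; the other case is symmetric.

Fix such an $s$. Let $U_i$ be the closed $D$-neighbourhood of $T_i$ of radius $\tau$. For small enough $\tau\in(0,s/10)$ we have:

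* (d) Every geodesic between $U_{i-1}$ and $U_i$ of length at most $s+4\tau$ contains the middle half of $\sigma_i$.

Indeed, counterexamples with $\tau\to0$ would have a subsequential limit. By (a) and (P3b) this limit is $\sigma_i$, which contradicts (P3a).

Finally choose $f=f_n$, supported in the union of the interiors of the $U_i$, such that each $T_i$ has $D_{h+f}$-diameter at most $\tau$, using paths in $V$. This is possible because $T_i$ has finite internal diameter in any connected open neighbourhood, and we may make $f$ very negative on a small such neighbourhood.

There are finitely many pairs $(I,I')$. Choose $N$ larger than all the indices $n$ used, and so large that the middle half of every $\sigma_i$ meets $\Theta_i$ in length at least $1/N$.

*Step 2: $\mathcal F_N$ holds.* Let $x,y$ be as in its definition. Put $X=D(x,\mathbb D)$ and $Y=D(y,\mathbb D)$. Since $\Gamma_{x,y}$ crosses $A(1/2,1)$ twice,
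$$D(x,y)\ge X+Y+40b .$$
Let $I,I'$ be arcs of the cover containing points of $\mathbb D$ nearest to $x$ and to $y$ respectively. The triangle inequality gives $D(y,I)\ge Y+39b$ and $D(x,I')\ge X+39b$. In particular $I\cap I'=\emptyset$. Use the choices made for this pair. By (c),
$$D(x,T_1\cup T_2)\ge X+3s,\qquad D(y,T_0\cup T_1)\ge Y+3s. \tag{3.1}$$

Let $D'=D_{h+f}\le D$, and let $\Gamma'$ be the $D'$-geodesic from $x$ to $y$. Travelling through $T_0,\sigma_1,T_1,\sigma_2,T_2$ gives
$$D'(x,y)\le X+Y+2s+3\tau<D(x,y). \tag{3.2}$$
The two notions of length agree outside $U_0\cup U_1\cup U_2$, so $\Gamma'$ meets this union. The first of the three sets it visits is $U_0$, and the last is $U_2$. Otherwise (3.1) would make its length at least $X+Y+3s-2\tau$, contrary to (3.2).

Call a subpath of $\Gamma'$ a *transition* if it joins two different sets $U_i$ and its interior avoids all three. There is no transition between $U_0$ and $U_2$, since by (b) this would make the length at least $X+Y+3s-4\tau$, again contrary to (3.2). So for $i=1,2$ there is a transition between $U_{i-1}$ and $U_i$.

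Let $u,v$ be its endpoints. Its $D$-length equals its $D'$-length, which is $D'(u,v)\le D(u,v)$. Hence it is a $D$-geodesic. Also $D'(u,v)\le s+4\tau$, so by (d) it contains the middle half of $\sigma_i$. The function $f$ vanishes near every interior point of a transition. Adding $f$ therefore changes neither length nor $\theta$ there. This proves $\mathcal F_N$. ∎

**Proof of Theorem 3.** Choose $N$, and then $N'$, so that
$$E=\mathcal E_N\cap\{\operatorname{around}A(1,2)\le N'\}\cap\{|(h,f_n)_\nabla|\le N'\text{ for all }n\le N\}$$
has probability at least $p(1/4,1/2)$. Here $(\cdot,\cdot)_\nabla$ is the Dirichlet inner product. The event $E$ is determined by $h|_V$.

Let $\Gamma=\Gamma_{0,10}$, and fix $L$ with $\mathbb P(D(0,10)\le L)>0$. For $k\ge2$, let $q$ range over $\frac1{16}r_k\mathbb Z^2\cap A(2,5)$, and define
$$\mathcal G_{q,k}=\{h^{q,r_k}\in E,\ \ \Gamma\cap B(q,r_k/2)\neq\emptyset,\ \ D(0,10)\le L\},\qquad W_k=\sum_q\omega(q,r_k)\mathbf 1_{\mathcal G_{q,k}} .$$
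By $(\ast)$, on $\mathcal G_{q,k}$ we have $\ell_h(\Gamma\cap B(q,r_k/2))\le N'\omega(q,r_k)$. So on $\{D(0,10)\le L\}$,
$$\ell_h\{z\in\Gamma\cap A(3,4):E\text{ occurs at }(z,k)\}\le N'W_k .$$
Average over $k$. By Lemma 2.2, the lower limit of the averages of the left side is at least $\frac12\ell_h(\Gamma\cap A(3,4))>0$. Fatou's lemma gives
$$\limsup_{k\to\infty}\mathbb E W_k>0. \tag{3.3}$$

Now put
$$\Phi_{q,k}(g)=\mathbf 1\{D_g(0,10)\le L\}\ \min_{i=1,2}\ \ell_g\big(\Gamma_{0,10}(g)\cap B(q,r_k)\cap\Theta_i(g)\big),$$
and let $\tilde f_n=f_n((\cdot-q)/r_k)$. Adding $\tilde f_n$ does not increase distances. Lemma 3.2 and scaling therefore give
$$\omega(q,r_k)\mathbf 1_{\mathcal G_{q,k}}\le N\sum_{n\le N}\Phi_{q,k}(h+\tilde f_n)\,\mathbf 1\{|(h,\tilde f_n)_\nabla|\le N'\}.$$
The function $\tilde f_n$ vanishes on the unit circle and has the same Dirichlet energy as $f_n$. By the Cameron–Martin formula,
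$$\mathbb E\,\Phi_{q,k}(h)=\mathbb E\Big[\Phi_{q,k}(h+\tilde f_n)\,e^{-(h,\tilde f_n)_\nabla-\frac12(f_n,f_n)_\nabla}\Big].$$
Hence, with $C$ independent of $k$,
$$\mathbb EW_k\le C\,\mathbb E\sum_q\Phi_{q,k}(h). \tag{3.4}$$

Each point lies in at most $C_1$ of the discs $B(q,r_k)$, where $C_1$ is absolute. So the sum in (3.4) is at most $C_1L$.

The sum also tends to zero almost surely. Given $\epsilon>0$, choose compact sets $K_i\subset\Gamma\cap\Theta_i$ containing all but $\epsilon$ of the length of $\Gamma\cap\Theta_i$. They are disjoint, so for large $k$ no disc $B(q,r_k)$ meets both. The sum is then at most $2C_1\epsilon$.

By bounded convergence $\mathbb EW_k\to0$, contradicting (3.3). ∎

## 4. A law of large numbers along a subsequence

Let $M\ge1$. An *observable* is a jointly measurable function $G(g,z)$, with values in $[-M,M]$, such that:

* $G(g,\cdot)$ is $2M$-Lipschitz;
* $G(g,z)=G(g(z+\cdot),0)$;
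* $G(g,z)$ depends only on $g|_{B(z,3)}$ modulo constants.

Fix an observable for Sections 4 and 5, and put
$$G_j(z)=G(h(r_j\cdot),z/r_j),\qquad S_n=\sum_{j=0}^{n-1}G_j .$$

**Proposition 4.1.** *There are a constant $m=m(\xi)\in[-M,M]$ and deterministic integers $K_i\to\infty$ such that almost surely, for every $R$,*
$$\sup\Big\{\Big|\int_P\Big(\frac{S_{K_i}}{K_i}-m\Big)\Big|:\ P\subset B(0,R)\text{ a geodesic}\Big\}\longrightarrow0 .$$

*Proof. Step 1: a constant weak limit.* Let $\mathbf M'$ be a probability measure equivalent to $\mathbf M$. Choose $K_i\to\infty$ such that $S_{K_i}/K_i$ converges weakly in $L^2(\mathbf M')$. By Mazur's lemma, there are finite convex combinations $\theta_i$ of $\{S_{K_j}/K_j:j\ge i\}$ that converge almost everywhere to the weak limit.

Define $\theta=\limsup_i\theta_i$ for every distribution and every point. This is a germ function. Indeed, if $g(z+2^k\cdot)-g'(z'+\cdot)$ is constant near $0$, then the two sequences $(G_j)$ eventually agree up to a shift of the index. Their partial sums thus differ by a bounded amount.

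By Theorem 3, the weak limit is a constant $m$. The functions $Y_i=S_{K_i}/K_i-m$ are uniformly bounded, so
$$\int Y_i\,F\,d\mathbf M\to0\qquad\text{for all }F\in L^1(\mathbf M). \tag{4.1}$$

*Step 2: a second moment.* Fix distinct rational points $x,y$ and rationals $0\le u<v\le1$. Let $P$ be the part of $\Gamma_{x,y}$ between times $uD(x,y)$ and $vD(x,y)$. Given $h$, sample $z,z'$ independently and uniformly by length on $P$. Let $\nu$ be the law of $(h,z,z')$. We claim that
$$\mathbb E\Big[\Big(\frac1{\operatorname{len}P}\int_PY_i\Big)^2\Big]=\int Y_i(z)Y_i(z')\,d\nu\to0. \tag{4.2}$$

Almost surely $z\ne z'$. Partition $\{z\neq z'\}$ into countably many Borel sets, each contained in a product $B\times B'$ of discs whose concentric doubles $U,U'$ have disjoint closures. By boundedness it suffices to treat one piece.

Let $h^U$ be $h|_U$ minus its average on $\partial B$. Let $\mathbf M_U$ be the $\sigma$-finite measure $\mathbb P(dh^U)\,\ell_{h^U}|_B(dz)$, and define $h^{U'}$ and $\mathbf M_{U'}$ likewise.

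Deleting a fixed number of initial terms $G_j$ changes $Y_i$ by a uniform $o(1)$. After this deletion, $Y_i(z)$ is a function of $(h^U,z)$ for $z\in B$. On $B$, the measures $\ell_h$ and $\ell_{h^U}$ differ by a positive random factor. So (4.1) shows that $Y_i\to0$ against every element of $L^1(\mathbf M_U)$. The same holds for $U'$.

Finite sums of product functions are dense in $L^1(\mathbf M_U\otimes\mathbf M_{U'})$. Hence $Y_i(z)Y_i(z')\to0$ against every element of that space.

On our piece, the $\nu$-law of $((h^U,z),(h^{U'},z'))$ has a density with respect to $\mathbf M_U\otimes\mathbf M_{U'}$. To see this, take a null set for the product measure. By Fubini's theorem and Lemma 2.1, its section at $(h^U,h^{U'})$ is almost surely null for $\ell_h\otimes\ell_h$. It is therefore $\nu$-null. This proves (4.2).

*Step 3: uniformity.* Pass to a subsequence along which $\int_PY_i\to0$ almost surely for all the countably many paths $P$ of Step 2. By boundedness, the convergence extends to all subsegments of geodesics with rational endpoints. By (P3c), it extends to all geodesics.

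Suppose that, along some subsequence, geodesics $P_i\subset B(0,R)$ satisfy $|\int_{P_i}Y_i|\ge\epsilon$. Their lengths are bounded above and below. By the Arzelà–Ascoli theorem, a further subsequence converges to a geodesic $P$. By (P3a), the length of the symmetric difference of $P_i$ and $P$ tends to zero. This contradicts $\int_PY_i\to0$. ∎

## 5. Exponential estimates

### 5.1 A criterion in one annulus

Fix $\eta\in(0,1)$ and $m\in[-M,M]$. For integers $w,K\ge1$, put
$$\lambda=2^{-w},\qquad J=w+5,\qquad \bar G_k=\frac1K\sum_{j=k+J}^{k+J+K-1}G_j .$$
For $\kappa\ge0$, let $Z(D,\kappa)$ be the supremum of $|\int_P(\bar G_0-m)|$ over paths $P$ in $\overline{A(\lambda/4,2)}$ whose endpoints $u,v$ satisfy
$$\operatorname{len}P\le(1+\kappa)\,D\big(u,v;A(\lambda/8,3)\big).$$
For $C>0$, define
$$E^1=\{\operatorname{around}A(3/4,1)<C\operatorname{across}A(3/4,1)\},$$
$$E^2=\{Z(D,\kappa)<\tfrac\eta2\operatorname{across}A(1/4,1/2)\}.$$
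The event $E^1$ is determined by $h|_{A(1/4,3)}$. Since $3r_J<\lambda/8$, the event $E^2$ is determined by $h|_{A(\lambda/8,3)}$. We use them in Lemma 2.2 with $\rho=1/4$ and $\rho=\lambda/8$ respectively. It is essential that the second annulus does not depend on $K$.

Call $(\xi,m)$ *$\eta$-admissible* if there are $C$, $w\ge16MC/\eta$, $K$ and $\kappa\in(0,1]$ such that, for the metric $D_h^\xi$,
$$\mathbb P(E^1)>p\Big(\frac14,\frac\eta{4M}\Big),\qquad \mathbb P(E^2)>p\Big(\frac\lambda8,\frac\eta{4M}\Big). \tag{5.1}$$

**Lemma 5.1.** *For each $\xi$ and $\eta$, the pair $(\xi',m(\xi))$ is $\eta$-admissible for all $\xi'$ in a neighbourhood of $\xi$.*

*Proof.* We first obtain (5.1) at $\xi$ with $\kappa=0$. Choose $C$ so that the first inequality holds, and fix $w\ge16MC/\eta$. The paths defining $Z(D,0)$ have bounded length. Each subpath shorter than the distance from $\overline{A(\lambda/4,2)}$ to $\partial A(\lambda/8,3)$ is a $D$-geodesic. So each of these paths is a concatenation of a bounded number of geodesics, with a random bound independent of $K$. Moreover $|\bar G_0-S_K/K|\le2MJ/K$. By Proposition 4.1, $Z(D,0)\to0$ almost surely along $K=K_i$. Fix $K$ for which the second inequality holds.

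Next let $D_n\to D$ locally uniformly, where all the metrics are proper length metrics inducing the Euclidean topology, and let $\kappa_n\to0$. Crossing distances converge. Subdivide a given path finely and join consecutive points by $D_n$-geodesics, which for large $n$ stay close to the path. This shows that
$$\limsup_n\operatorname{around}_{D_n}A\le\operatorname{around}_DA,\qquad \limsup_nD_n(u_n,v_n;A)\le D(u,v;A)$$
whenever $u_n\to u$ and $v_n\to v$ in an open annulus $A$.

Consider paths $P_n$ allowed in $Z(D_n,\kappa_n)$, parametrized by $D_n$-length. Along a subsequence their endpoints converge to some $u,v$, their lengths converge to some $T\le D(u,v;A(\lambda/8,3))$, and the paths converge uniformly. The limit is $1$-Lipschitz for $D$ on $[0,T]$ and lies in $\overline{A(\lambda/4,2)}$. Its length is at least $D(u,v;A(\lambda/8,3))\geq T$, so it has unit speed and is allowed in $Z(D,0)$. Since $\bar G_0$ is continuous,
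$$\limsup_nZ(D_n,\kappa_n)\le Z(D,0).$$

Finally, let $\xi_n\to\xi$, and take $\kappa_n=1/n$. By (P5), after passing to a subsequence, constant multiples of $D_h^{\xi_n}$ converge almost surely to $D_h^\xi$. (For $\xi_n\equiv\xi$ this is trivial.) The events $E^1,E^2$ are defined by strict inequalities and are unaffected by constant multiples. Fatou's lemma gives (5.1) for $(\xi_n,\kappa_n)$ for all large $n$ in the subsequence. Since the sequence $\xi_n$ was arbitrary, the lemma follows. ∎

### 5.2 From one annulus to all scales

**Proposition 5.2.** *Suppose $(\xi,m)$ is $\eta$-admissible. There is a deterministic $\delta_0>0$ such that, for $0<|\delta|\le\delta_0$, almost surely*
$$\limsup_{n\to\infty}\frac1n\log\int_\Gamma e^{\delta(S_n-mn)}\le7\eta|\delta|\quad\text{for every geodesic }\Gamma, \tag{5.2}$$
$$\liminf_{n\to\infty}\frac1n\log\ \inf_{P\text{ crossing }A(1,2)}\int_Pe^{\delta(S_n-mn)}\ge-7\eta|\delta|. \tag{5.3}$$

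*Proof.* We introduce the weight one scale at a time. At each stage, an optimal path is almost a geodesic on the current scale, so $E^2$ applies to it.

*Step 1: regular points.* Let $\mathcal R_k$ be the set of $z$ such that $E^2$ occurs at $(z,k)$, and $E^1$ occurs at $(z,j)$ for at least $w/2$ values $j\in\{k+1,\dots,k+w\}$.

The number of $k<n$ violating the second condition is at most twice the number of $j<n+w$ at which $E^1$ fails. By Lemma 2.2, almost surely, for each $R$ and all large $n$,
$$\sup_{|z|\le R}\#\{k<n:z\notin\mathcal R_k\}\le\eta n/M. \tag{5.4}$$
Define the Lipschitz cutoff
$$\chi_k(z)=\max\Big\{0,\ 1-\frac{8\operatorname{dist}(z,\mathcal R_k)}{\lambda r_k}\Big\},$$
where the distance is Euclidean.

*Step 2: averaging near a regular point.* Write $r=r_k$. Call a path *$k$-taut* if, for every disc $B$ of radius $3r$, each subpath contained in $B$ has length at most $1+\kappa$ times the $D(\cdot,\cdot;B)$-distance between its endpoints.

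Let $P$ be $k$-taut and let $z=P(t)$ satisfy $\chi_k(z)>0$. Suppose that $P$ is outside $B(z,r)$ at some time before $t$ and at some time after $t$. Let $s$ be the last such time before $t$, and $u$ the first after $t$. We claim that
$$\Big|\int_{P|_{[t,u]}}(\bar G_k-m)\Big|\le\eta(u-t). \tag{5.5}$$

Choose $z_0\in\mathcal R_k$ with $|z-z_0|<\lambda r/8$. The annulus in the event $E^1$ at $(z_0,j)$ lies in $A(z_0;5r_j/8,9r_j/8)$. For $k<j\le k+w$ these annuli are disjoint, lie in $B(z,r)$, and surround $B(z,\lambda r/2)$. The path $P|_{[t,u]}$ crosses all of them, and $E^1$ holds for at least $w/2$ of them. So one of them contains a loop of length at most $2C(u-t)/w$.

Both $P|_{[s,t]}$ and $P|_{[t,u]}$ meet this loop. Let $u'$ be the last time in $[t,u]$ at which $P$ meets it. Tautness gives
$$u'-t\le(1+\kappa)\frac{2C}w(u-t)\le\frac{\eta}{4M}(u-t).$$
Since $|\bar G_k-m|\le2M$, the interval $[t,u']$ contributes at most $\eta(u-t)/2$ to (5.5).

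Let $q$ be the grid point used for $E^2$ at $(z_0,k)$. Then $|q-z|<\lambda r/4$. The path $P|_{[u',u]}$ avoids $B(z,\lambda r/2)$, since otherwise it would meet the loop again. It therefore lies in $\overline{A(q;\lambda r/4,2r)}$. By tautness in $B(q,3r)$, its rescaling is one of the paths allowed in $E^2$. Its contribution is thus at most
$$\tfrac\eta2\operatorname{across}A(q;r/4,r/2)\le\tfrac\eta2(u-t).$$
This proves (5.5).

*Step 3: the weights.* Put $\zeta=|\delta|$. For an integer $k_0\ge0$ to be chosen later, define
$$\varphi_k=\operatorname{sgn}(\delta)(\bar G_k-m)-4M(1-\chi_k)-2\eta,\qquad \Psi_n=\sum_{k=k_0}^{n-1}\varphi_k .$$
These functions have the following properties.

* $|\varphi_k|\le8M$, and $\varphi_k<0$ wherever $\chi_k<1/2$.
* $\varphi_k$ is $\Lambda2^k$-Lipschitz, where $\Lambda=M2^{J+K}+32M/\lambda$. Hence $\Psi_k$ and $\Psi_{k+1}$ oscillate by at most $12\Lambda$ on every disc of radius $3r_k$.
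* On a segment as in (5.5), the integral of $\varphi_k$ is at most $-\eta(u-t)$.

Also $\sum_{k<n}\bar G_k-S_n$ is uniformly bounded. So (5.4) gives, on each compact set and for all large $n$,
$$\operatorname{sgn}(\delta)(S_n-mn)\le\Psi_n+7\eta n. \tag{5.6}$$

*Step 4: adding one scale.* Let $k\ge k_0$ and $R\geq 3$. Consider either of the following situations.

1. $P\subset B(0,R)$ is a geodesic, and $W=e^{\zeta\Psi_k}$.
2. $W=e^{-\zeta\Psi_{k+1}}$, and $P$ minimizes $\int_PW$ among crossings of $A(1,2)$.

In the second situation a minimizer exists by the Arzelà–Ascoli theorem, and it lies in $\overline{A(1,2)}$. We claim that if $\zeta$ is below a deterministic threshold $\delta_0$, then
$$\int_PWe^{\zeta\varphi_k}\le\int_PW+C_R2^{-\beta k/2}, \tag{5.7}$$
where $C_R$ is random but independent of $k_0$, $k$ and $P$.

Require $e^{12\Lambda\zeta}\le1+\kappa$. Then $P$ is $k$-taut. In the second situation this holds because each subpath minimizes $\int W$ between its endpoints, and $W$ varies by a factor of at most $1+\kappa$ on discs of radius $3r_k$. In both situations, since $|\Psi_{k+1}|\le8M(k+1)$, every subpath has length at most $e^{16M\zeta(k+1)}$ times the $D$-distance between its endpoints.

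Let $[0,T]$ be the time interval of $P$. Let $t_-$ be the first time that $|P(t)-P(0)|=2r_k$, or $T$ if there is none. Let $t_+$ be the last time that $|P(t)-P(T)|=2r_k$, or $0$ if there is none. We have $We^{\zeta\varphi_k}\le e^{8M\zeta(k+1)}$. By (P2), the integral of $We^{\zeta\varphi_k}$ over $[0,t_-]\cup[t_+,T]$ is therefore at most a random constant times
$$e^{24M\zeta(k+1)}r_k^\beta .$$
This is at most $C_R2^{-\beta k/2}$ provided $48M\zeta\le\beta\log2$.

For $t\in[t_-,t_+]$, the path is outside $B(P(t),r_k)$ both at some earlier time and at some later time. Put $u_0=t_-$. Recursively, let $t_i$ be the first time in $[u_{i-1},t_+]$ with $\chi_k(P(t_i))\ge1/2$, and let $u_i$ be the next exit time from $B(P(t_i),r_k)$. By uniform continuity this stops after finitely many steps.

On $[t_i,u_i]$, the oscillation bound gives
$$W\,(e^{\zeta\varphi_k}-1)=W(P(t_i))\big(\zeta\varphi_k+O(\zeta^2)\big),$$
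with a constant depending only on $M$ and $\Lambda$. The integral over this interval is thus at most
$$W(P(t_i))\,(u_i-t_i)\big(-\zeta\eta+O(\zeta^2)\big),$$
which is nonpositive for $\zeta$ below a deterministic threshold. At the remaining times of $[t_-,t_+]$ we have $\chi_k<1/2$, so $W(e^{\zeta\varphi_k}-1)<0$. Adding the contributions proves (5.7).

*Step 5: summation.* For a geodesic $\Gamma$, take $k_0=0$ and sum (5.7) in the first situation. This gives $\sup_n\int_\Gamma e^{\zeta\Psi_n}<\infty$. Together with (5.6), it proves (5.2).

Let $L_k$ be the minimum of $\int_Pe^{-\zeta\Psi_k}$ over crossings of $A(1,2)$. In the second situation, (5.7) gives $L_k\le L_{k+1}+C_32^{-\beta k/2}$. Also $L_{k_0}=\operatorname{across}A(1,2)$, whatever $k_0$ is. Choose $k_0$, depending on $h$, so that
$$C_3\sum_{k\ge k_0}2^{-\beta k/2}\le\tfrac12\operatorname{across}A(1,2).$$
Then $\inf_nL_n>0$. Every crossing contains a crossing inside $\overline{A(1,2)}$, so (5.6) gives (5.3) with $-\delta$ in place of $\delta$. Both signs of $\delta$ were allowed, so the proof is complete. ∎

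**Corollary 5.3.** *For each $\xi$, almost surely, $S_n/n\to m(\xi)$ at almost every point of every geodesic. The function $\xi\mapsto m(\xi)$ is continuous.*

*Proof.* Suppose $(\xi',m)$ is $\eta$-admissible, and let $\Gamma$ be a $D_h^{\xi'}$-geodesic. By (5.2) with $\delta=\pm\delta_0$ and Markov's inequality, the length of $\Gamma\cap\{|S_n-mn|>8\eta n\}$ decays exponentially in $n$. By the Borel–Cantelli lemma for the length measure,
$$\limsup_n|S_n/n-m|\le8\eta\quad\text{almost everywhere on }\Gamma .$$
By Lemma 5.1 we may take $\xi'=\xi$, $m=m(\xi)$ and $\eta\downarrow0$. This gives the first assertion. Taking instead $\xi'$ near $\xi$, and using the first assertion at $\xi'$, gives $|m(\xi')-m(\xi)|\le8\eta$. ∎

## 6. Proofs of Theorems 1 and 2

Let $\psi$ be a smooth radial probability density supported in $A(1/2,1)$. Let $H_n$ be the convolution of $h$ with $r_n^{-2}\psi(\cdot/r_n)$. We first approximate $H_n$ by sums of bounded observables.

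**Lemma 6.1.** *There is a constant $C_0$ such that, for every $M\ge1$, some observable with bound $M$ has partial sums $S_n^M$ satisfying, almost surely,*
$$\limsup_{n\to\infty}\ \sup_{|z|\le R}\frac{|H_n(z)-S_n^M(z)|}{n}\le\frac{C_0}M\qquad\text{for all }R .$$
*Neither $C_0$ nor the observable depends on $\xi$.*

*Proof.* Let $v_j=H_{j+1}-H_j$. This is a smooth function, defined for every distribution and unchanged by adding a constant. Write $[x]_M=\max(-M,\min(x,M))$, and set
$$G(h,z)=\inf_{z'\in\mathbb C}\big([v_0(z')]_M+2M|z-z'|\big).$$
The infimum may be restricted to $|z'-z|\le1$, so $G$ is an observable. Put
$$X_j(x)=\sup_{|z-x|\le2r_j}\big(|v_j(z)|+r_j|\nabla v_j(z)|\big).$$
Let $|z-x|\le r_j$. If $X_j(x)\le M$, then $G_j(z)=v_j(z)$. Otherwise $|G_j(z)-v_j(z)|\le2X_j(x)\le2X_j(x)^2/M$. So for $|z-x|\le r_n$,
$$|H_n(z)-H_0(z)-S_n^M(z)|\le\frac2M\sum_{j<n}X_j(x)^2. \tag{6.1}$$

For fixed $x$, the quantity $\mathcal N=(\sum_{j<n}X_j(x)^2)^{1/2}$ is a seminorm of the field. Scale invariance gives $\mathbb E\mathcal N^2=O(n)$.

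Now evaluate $X_j(x)$ on a function $g$ of finite Dirichlet energy. The kernel defining $v_j$ has mean zero. The Poincaré and Cauchy–Schwarz inequalities give
$$X_j(x)\le\frac C{r_j}\int_{B(x,3r_j)}|\nabla g|\le C'\sum_{i\ge j}2^{j-i}\|\nabla g\|_{L^2(A(x;3r_{i+1},3r_i))}.$$
By Young's convolution inequality, $\mathcal N(g)\le C''\|\nabla g\|_{L^2}$, uniformly in $n$ and $x$.

Gaussian concentration now gives a constant $C_0$ with $\mathbb P(\mathcal N^2>C_0n/2)\le e^{-2n}$. Take a union bound over the $O(4^n)$ points of $r_n\mathbb Z^2\cap B(0,R+1)$, and use the Borel–Cantelli lemma and (6.1). ∎

We also need two standard uniform estimates. Write $\varepsilon=r_n$. Almost surely, uniformly over $x\in\varepsilon\mathbb Z^2$ in a bounded set,
$$\sup_{|z-x|\le4\varepsilon}\ \sup_{r\in[\varepsilon/2,\varepsilon]}|h_r(z)-h_\varepsilon(x)|=o(n), \tag{6.2}$$
$$\operatorname{across}A(x;2\varepsilon,3\varepsilon)\ge e^{-o(n)}\omega(x,\varepsilon),\qquad\operatorname{around}A(x;2\varepsilon,3\varepsilon)\le e^{o(n)}\omega(x,\varepsilon). \tag{6.3}$$
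Indeed, the law of the left side of (6.2) does not depend on $x$ or $n$. It has Gaussian tails, being the supremum of the modulus of a continuous Gaussian process on a compact set. For (6.3), use scaling and the moments in (P2). In both cases a union bound and the Borel–Cantelli lemma finish the argument.

Since $H_n(z)$ is an average of $h_r(z)$ over $r\in[\varepsilon/2,\varepsilon]$, the estimate (6.2) also holds with $H_n(z)$ in place of $h_r(z)$.

The next lemma compares the two clocks.

**Lemma 6.2.** *Let $\xi,\xi+\delta\in(0,\xi_c)$. With lengths measured by $D_h^\xi$, almost surely*
$$\lim_{n\to\infty}\frac1n\log\ \inf_{P\text{ crossing }A(1,2)}\int_Pe^{\delta H_n}=\big(a(\xi+\delta)-a(\xi)\big)\log2 .$$

*Proof.* Let $D^{(1)}$ be the length metric obtained by weighting $D_h^\xi$-length by $\varepsilon^{a(\xi+\delta)-a(\xi)}e^{\delta H_n}$. Let $D^{(2)}=D_h^{\xi+\delta}$. By (6.2) and (6.3), both metrics satisfy (6.3) with $\varepsilon^{a(\xi+\delta)}e^{(\xi+\delta)h_\varepsilon(x)}$ in place of $\omega(x,\varepsilon)$. So for $\{i,j\}=\{1,2\}$ and $A_x=A(x;2\varepsilon,3\varepsilon)$,
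$$\operatorname{around}_{D^{(j)}}A_x\le e^{o(n)}\operatorname{across}_{D^{(i)}}A_x .$$

Let $P$ be a shortest $D^{(i)}$-crossing of a fixed annulus $A(R_1,R_2)$. Let $\mathcal X$ be the set of $x\in\varepsilon\mathbb Z^2$ at distance less than $\varepsilon$ from $P$. For large $n$, the path $P$ crosses $A_x$ for each $x\in\mathcal X$, and these annuli have bounded overlap. We can therefore choose loops $\mathcal L_x\subset A_x$, for $x\in\mathcal X$, whose total $D^{(j)}$-length is at most $e^{o(n)}$ times the $D^{(i)}$-length of $P$.

If $\varepsilon\le|x-x'|<2\varepsilon$, then $\mathcal L_x$ and $\mathcal L_{x'}$ intersect. Indeed, $\mathcal L_{x'}$ meets the ray from $x'$ through $x$ inside $B(x,2\varepsilon)$, and meets the opposite ray outside $B(x,3\varepsilon)$. So it crosses $A_x$.

The discs $B(x,\varepsilon)$, $x\in\mathcal X$, cover the connected set $P$. Hence the union of the loops is connected. It comes within $4\varepsilon$ of both endpoints of $P$, so
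$$\operatorname{across}_{D^{(j)}}A(R_1+4\varepsilon,R_2-4\varepsilon)\le e^{o(n)}\operatorname{across}_{D^{(i)}}A(R_1,R_2).$$
The $D^{(2)}$-distance across a fixed annulus is positive, finite and independent of $n$. Taking $(i,R_1,R_2)=(1,1,2)$ and then $(2,1/2,3)$ shows that $\log\operatorname{across}_{D^{(1)}}A(1,2)=o(n)$. This is the assertion. ∎

**The function $a$ is $C^1$.** Let $m_M(\xi)$ be the constant associated with the observable of Lemma 6.1. Fix $\xi$, $M$ and $\eta$. By Lemma 5.1, Proposition 5.2 applies to $(\xi,m_M(\xi))$.

Bound the infimum in Lemma 6.2 from below using (5.3). Bound it from above using (5.2) for a geodesic crossing $A(1,2)$. With Lemma 6.1, this gives, for all sufficiently small $\delta\ne0$,
$$\Big|\frac{a(\xi+\delta)-a(\xi)}{\delta}\,\log2-m_M(\xi)\Big|\le7\eta+\frac{C_0}M .$$
Let $\delta\to0$ and then $\eta\to0$. The upper and lower limits of the difference quotient differ by at most $2C_0/(M\log2)$. Since $M$ is arbitrary, $a'(\xi)$ exists. Moreover
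$$\sup_{\xi\in(0,\xi_c)}\big|a'(\xi)\log2-m_M(\xi)\big|\le C_0/M. \tag{6.4}$$
By Corollary 5.3, $a'$ is a uniform limit of continuous functions. So $a$ and $Q$ are $C^1$.

**The thickness.** Put $\alpha=a'(\xi)$. Apply Corollary 5.3, Lemma 6.1 and (6.4) for all integers $M$. Almost surely,
$$\frac{H_n(z)}{n\log2}\to\alpha$$
at almost every point $z$ of every geodesic. By (6.2), $h_r(z)/\log(1/r)\to\alpha$ at these points.

**The local exponents.** Let $z=\Gamma(t)$ be such a point, with $0<t<T$, and put $\Delta=\xi(Q-\alpha)$. For $\varepsilon=r_n$, choose $x\in\varepsilon\mathbb Z^2$ with $|x-z|<\varepsilon$. Then $\omega(x,\varepsilon)=\varepsilon^{\Delta+o(1)}$.

The annulus $A(x;2\varepsilon,3\varepsilon)$ surrounds $B(z,\varepsilon)$ and lies in $B(z,4\varepsilon)$. For large $n$, both endpoints of $\Gamma$ are outside the latter disc. By $(\ast)$ and (6.3),
$$\operatorname{diam}\{s:\Gamma(s)\in B(z,\varepsilon)\}\le\varepsilon^{\Delta+o(1)},\qquad
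\inf\{|s-t|:\Gamma(s)\notin B(z,4\varepsilon)\}\ge\varepsilon^{\Delta+o(1)} .$$
By (P2), the infimum on the right is $O(\varepsilon^\beta)$. Hence $\Delta\ge\beta>0$. The two displayed bounds now give the second and third limits in Theorem 2.

**The function $d_\gamma$.** From $a=\xi Q$ we get $-\xi^2Q'(\xi)=\xi(Q-\alpha)=\Delta>0$. So $Q$ has a $C^1$ inverse. It follows that
$$\xi(\gamma)=Q^{-1}\Big(\frac2\gamma+\frac\gamma2\Big)\qquad\text{and}\qquad d_\gamma=\frac\gamma{\xi(\gamma)}$$
are $C^1$ on $(0,2)$. Differentiating $Q(\gamma/d_\gamma)=2/\gamma+\gamma/2$ gives
$$Q'(\xi)\,\frac{d_\gamma-\gamma d_\gamma'}{d_\gamma^2}=\frac12-\frac2{\gamma^2},$$
that is, $\Delta\,(d_\gamma-\gamma d'_\gamma)=2-\gamma^2/2$. This completes the proofs of Theorems 1 and 2. ∎
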